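# Roots of polynomials and optimal unique continuation in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Cauchy problem for differential operators of order $m$ in two variables whose non-real characteristic roots may collide in an arbitrary way. Suppose that these roots have multiplicity at most $r$, and that the real roots are simple and stay real. We prove uniqueness across noncharacteristic curves when the leading coefficients are of class $C^{r-1,1}$ and the remaining terms have bounded coefficients and order at most $m-r/2$. In the elliptic case a solution is determined by its values on any set of positive measure. In particular, every smooth elliptic operator in the plane without lower order terms has the unique continuation property. For $r\ge2$ the class $C^{r-1,1}$ and the order $m-r/2$ are optimal. The main tool is a potential theoretic strengthening, in any number of parameters, of Parusiński and Rainer's theorem on the Sobolev regularity of roots. We give applications to global solvability and Runge approximation, to symmetric operators, and to fully nonlinear equations.

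## 1. Introduction

Carleman [4], in two variables, and Calderón [3], in general, proved uniqueness in the Cauchy problem for operators with simple characteristic roots. Where roots collide, they usually cease to be Lipschitz functions of the point, and the classical proofs break down. The known results on multiple non-real roots therefore concern special situations:

- the leading coefficients are constant ([17], [10]);
- the principal part is built from powers of operators with simple roots ([21], [23]);
- the roots are assumed to be smooth or Lipschitz ([12], [19], [25]);
- the roots may be non-smooth, but are at most double or triple, and the operator belongs to a particular class with $C^\infty$ coefficients ([24], [7], [8]).

On the other hand, Cohen [5] and Pliś [20] found elliptic equations in two variables for which uniqueness fails. Some of Pliś's examples have $C^\infty$ coefficients.

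In this paper we treat, in two variables, non-real roots of arbitrary and variable multiplicity, with no hypothesis on their regularity or on the way they meet. Our starting point is a theorem of Parusiński and Rainer [18], which answers a question arising from Spagnolo's work on local solvability [22]. It says that the continuous roots of a $C^{n-1,1}$ curve of monic polynomials of degree $n$ lie in $W^{1,p}$ for $1\le p<n/(n-1)$. With $C^{n-1,\beta}$ coefficients, $\beta<1$, they can have infinite variation. We show that the same threshold decides uniqueness in the Cauchy problem.

### 1.1. Main results

Let $\Omega\subseteq\mathbb R^2$ be open and let
$$P=P(z,\partial)=\sum_{|\alpha|=m}a_\alpha(z)\,\partial^\alpha,\qquad z\in\Omega, \tag{1.1}$$
have complex coefficients. The *characteristic roots* at $z$ are the zeros of $P(z,\cdot)$ in $\mathbb{CP}^1$. For an integer $1\le r\le m$ we consider scalar or vector valued functions $u\in W^{m,2}_{\rm loc}(\Omega)$ such that
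$$|Pu|\le C\sum_{|\alpha|\le m-r/2}|\partial^\alpha u|\qquad\text{almost everywhere.} \tag{1.2}$$

**Theorem 1.** *Let $\Sigma$ be a $C^1$ curve through $z_0\in\Omega$ which is noncharacteristic for $P$ at $z_0$. Assume that*

1. *the coefficients $a_\alpha$ are of class $C^{r-1,1}$ near $z_0$,*
2. *the non-real characteristic roots at $z_0$ have multiplicity at most $r$,*
3. *the real characteristic roots at $z_0$ are simple and remain real near $z_0$.*

*If $u$ satisfies (1.2) and vanishes on one side of $\Sigma$, then $u$ vanishes near $z_0$.*

If the coefficients are real, a simple real root remains real automatically. For elliptic operators condition (3) is void, and more is true.

**Theorem 2.** *Let $\Omega$ be connected. Let $P$ be elliptic, with coefficients in $C^{r-1,1}_{\rm loc}(\Omega)$ and characteristic roots of multiplicity at most $r$. If $u$ satisfies (1.2) and vanishes on a set of positive Lebesgue measure, then $u\equiv0$.*

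The choice $r=m$ is always allowed, which gives the following.

**Corollary 1.** *Every elliptic operator (1.1) with $C^{m-1,1}$ coefficients on a planar domain has the unique continuation property, even from sets of positive measure. This persists under the addition of terms of order at most $m/2$ with bounded coefficients.*

Thus the smooth counterexamples in the plane cannot do without their lower order terms. To our knowledge, Corollary 1 is new even for the equation $Pu=0$ with $C^\infty$ coefficients.

The results cannot be improved in the following respects.

- For each $r\ge2$, uniqueness fails for an elliptic equation $Pu=0$ of order $r$ whose coefficients are in $C^{r-1,\beta}$ for all $\beta<1$.
- For $r\le2$ all lower order terms are allowed in (1.2). For $r\ge3$, uniqueness fails if one more derivative is allowed, even when $P$ has constant coefficients. The examples for this and the previous point are essentially Cohen's; see Appendix A.
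- There is no analogue in $\mathbb R^3$. Pliś [20] constructed a real elliptic operator of order four there, with $C^\infty$ coefficients and a nontrivial compactly supported solution. Its roots are at most double.
- In Theorem 2, vanishing to infinite order at one point is not enough, even for simple roots (Alinhac [1]).

The proofs rest on a new regularity property of roots. Let
$$Q_{a(x)}(Z)=Z^n+\sum_{j=1}^na_j(x)Z^{n-j},$$
where $x$ ranges over a ball $B\subseteq\mathbb R^d$, and let $\Lambda(x)$ be the unordered $n$-tuple of its roots. We use the distance $\mathbf d(\Lambda,\Lambda')=\min_\pi\max_j|\lambda_j-\lambda'_{\pi(j)}|$, where $\pi$ runs over the permutations. For any continuous map $\Lambda$ from $B$ to a metric space put
$$\mathcal D_B\Lambda(x):=\sup_{y\in B\setminus\{x\}}\frac{\mathbf d(\Lambda(x),\Lambda(y))}{|x-y|}\in[0,\infty].$$
Fix $\kappa\ge1$. For a real Lipschitz function $\phi$ we write
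$$\mathcal M\phi\ge f$$
if $f$ is locally integrable and $\operatorname{tr}(A\nabla^2\phi)\ge f$ in the sense of distributions for every constant symmetric matrix $A$ with $I\le A\le\kappa I$. So $\mathcal M$ is Pucci's minimal operator. We write $B_\ell$ for the open ball of radius $\ell$ about $0$.

**Theorem 3.** *Let $a_j\in C^{n-1,1}(\overline{B_2})$, where $B_2\subseteq\mathbb R^d$, and let $1\le p<n/(n-1)$. There is a Lipschitz function $\phi:B_1\to\mathbb R$ such that*
$$\mathcal M\phi\ge(\mathcal D_{B_2}\Lambda)^p\ \text{ in }B_1,\qquad \operatorname{Lip}(\phi)\le C(d,n,p,\kappa)\max_{1\le j\le n}\|a_j\|_{C^{n-1,1}(\overline{B_2})}^{p/j}.$$

**Remark 1.** For $d=1$ the theorem says that $f=\mathcal D_{B_2}\Lambda$ lies in $L^p(B_1)$. A continuous root maps an interval $J\subseteq B_1$ to a connected set which, for each $x\in J$, is covered by $n$ closed discs of radius $f(x)|J|$. Its oscillation on $J$ is therefore at most $2n\int_Jf$, and we recover the local $W^{1,p}$ regularity of [18]. For $d\ge2$, an $L^p$ bound with $p<2$ does not in general yield a Lipschitz potential $\phi$, and it is the potential that we need.

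### 1.2. Open problems

**Open Problem 1.** Can $\phi$ in Theorem 3 be chosen convex?

**Open Problem 2.** Does Theorem 1 extend to simple real roots which become non-real near $z_0$ but satisfy the Nirenberg–Treves condition (P)?

### 1.3. Strategy of the proof

A factor $\partial_t-\lambda\partial_x$ with constant $\lambda\notin\mathbb R$ satisfies a Carleman estimate with weight $e^{\tau\Phi}$ whenever $\Phi$ is subharmonic for the conformal structure defined by $\lambda$. If $\mathcal M\Phi\ge F$, the estimate gains a factor $(\tau F)^{1/2}$ for all non-real roots at once. Theorem 3 provides a weight with bounded gradient for which $F$ is a large multiple of the slope of the roots.

Around each point we then take the ball on which the radius times the oscillation of the roots is about $1/\tau$. On this ball the gain beats both the error from freezing the coefficients and the error from cutting off. The roots are never differentiated, and no continuous labelling of them is used. Localizing and freezing coefficients in Carleman estimates goes back to Hörmander [12] and Pederson [19]. Weights adapted to rough *lower order* coefficients were used by Wolff [26] and by Koch and Tataru [14].

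Theorem 3 is proved by induction on the degree. As in [18], we use the Tschirnhausen transformation and a universal splitting to reduce the problem to radicals, whose regularity in one variable was found by Ghisi and Gobbino [9]. We replace the additivity of integrals by a gluing lemma for potentials. For radicals we use a decomposition of Fefferman–Phong type [6]. Maximal difference quotients such as $\mathcal D_B\Lambda$ are familiar from the theory of Sobolev spaces on metric spaces [11].

### 1.4. Structure of the paper

Section 2 contains the gluing lemma. Radicals are treated in Section 3, and Theorem 3 is proved in Section 4. Section 5 collects pointwise estimates for the operator, and Section 6 contains the Carleman estimate. Theorems 1 and 2 are proved in Section 7. Applications follow in Section 8, and the counterexamples are in Appendix A.

## 2. Potentials

### 2.1. Notation

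For a ball $U$, let $cU$ be the concentric ball with $c$ times the radius. We denote by $|\nabla^ig(x)|$ the norm of the $i$th derivative as a multilinear map. For $g\in C^{n-1,1}(\overline B)$ we put
$$\|g\|_{n,B}:=\max_{0\le i\le n}\|\nabla^ig\|_{L^\infty(B)}.$$
On a ball $B$ of radius $\ell$ we have the standard interpolation inequality
$$\ell^i\|\nabla^ig\|_{L^\infty(B)}\le C(d,n)\big(\|g\|_{L^\infty(B)}+\ell^n\|\nabla^ng\|_{L^\infty(B)}\big),\qquad 0\le i\le n. \tag{2.1}$$

For a measurable function $f:B\to[0,\infty]$ define
$$[f]_B:=\inf\{\ell^{-1}\operatorname{Lip}(\phi):\ \mathcal M\phi\ge f\text{ in }B\}\in[0,\infty].$$
A finite infimum is attained, by the Arzelà–Ascoli theorem. The functional $[\cdot]_B$ is monotone, subadditive and positively homogeneous. It is unchanged if $f$ and $B$ are translated or dilated together. The function $\frac12|x-x_0|^2$, where $x_0$ is the center of $B$, shows that $[1]_B\le1$.

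### 2.2. Gluing

**Lemma 1.** *Let $X\subseteq\mathbb R^d$ and let $\ell:X\to[0,\infty)$ be $\frac14$-Lipschitz. There are countably many balls $U_i=B(x_i,\ell(x_i))$ such that the $\frac12U_i$ cover $\{\ell>0\}$ and no point lies in more than $C(d)$ of the $U_i$.*

*Proof.* Choose a maximal family of points $x_i\in\{\ell>0\}$ for which the balls $\frac1{10}U_i$ are disjoint. If $\ell(x)>0$, then $|x-x_i|<(\ell(x)+\ell(x_i))/10$ for some $i$. By the Lipschitz condition, $x\in\frac12U_i$. Two intersecting balls $U_i,U_j$ have radii in ratio at most $5/3$, so comparing volumes bounds the overlap. ∎

**Lemma 2.** *Let $B$ be a ball of radius $\ell$, let $\varrho:B\to[0,1]$ be $1$-Lipschitz, let $0<c\le\frac14$, and put $U_x=B(x,c\varrho(x))$. Let $f\ge0$ be measurable on $B\cup\bigcup_xU_x$, and let $F\ge0$ be measurable on $B$. Assume that $f\le F$ on $\{\varrho=0\}$ and that, for some constant $K$,*
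$$[f]_{U_x}\le\min\Big\{\inf_{U_x\cap B}F,\ \frac K{\varrho(x)}\Big\}\qquad\text{whenever }\varrho(x)>0.$$
*Then $[f]_B\le C(d,\kappa)\,([F]_B+K/\ell)$.*

*Proof.* We may assume that $[F]_B<\infty$; let $\phi_F$ attain it. Apply Lemma 1 to $c\varrho$. Let $\ell_i$ be the radius of $U_i$, and let $\phi_i$ attain $[f]_{U_i}$, with $\phi_i(x_i)=0$. Take $\chi_i\in C_c^\infty(U_i)$ with $0\le\chi_i\le1$, $\chi_i=1$ on $\frac12U_i$, and $|\nabla^k\chi_i|\le C\ell_i^{-k}$ for $k=1,2$.

We have $|\nabla\phi_i|\le\ell_i[f]_{U_i}$ and $|\phi_i|\le\ell_i^2[f]_{U_i}$. The product rule gives
$$\|\chi_i\phi_i\|_{L^\infty}+\operatorname{Lip}(\chi_i\phi_i)\le CK,\qquad \mathcal M(\chi_i\phi_i)\ge\chi_if-CF\mathbf 1_{U_i}\quad\text{in }B.$$
By bounded overlap there is $C_1=C_1(d,\kappa)$ such that, for all $N$,
$$\mathcal M\Big(\sum_{i\le N}\chi_i\phi_i+C_1\phi_F\Big)\ge\sum_{i\le N}\chi_if+F\quad\text{in }B.$$
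The functions in parentheses have Lipschitz constant at most $C(K+\ell[F]_B)$. They converge pointwise, and hence uniformly. The right-hand sides increase to a function which is at least $f$. Monotone convergence completes the proof. ∎

### 2.3. The basic potential

**Lemma 3.** *Let $0<\theta<1$ and $R\ge1$. Let $G$ be a real function on $B=B_{1/(2R)}$ with $\|G\|_{2,B}\le R$ and $|\nabla G|\ge\frac12$. Then $[\,|G|^{-\theta}]_B\le C(d,\kappa,\theta,R)$.*

*Proof.* For $\eta>0$ define $h_\eta$ by $h_\eta(0)=h_\eta'(0)=0$ and $h_\eta''(s)=(|s|+\eta)^{-\theta}$. Then $|h_\eta'|\le R/(1-\theta)$ on $[-R,R]$. Hence the functions $h_\eta(G)$ are uniformly Lipschitz, and for $I\le A\le\kappa I$,
$$\operatorname{tr}\big(A\nabla^2h_\eta(G)\big)=h_\eta''(G)\,A\nabla G\cdot\nabla G+h_\eta'(G)\operatorname{tr}(A\nabla^2G)\ge\tfrac14(|G|+\eta)^{-\theta}-C.$$
Add $C|x|^2$ and let $\eta\to0$. ∎

## 3. Radicals

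**Proposition 1.** *Let $1\le p<n/(n-1)$ and $R\ge1$. Let $g$ be complex valued with $\|g\|_{n,B_2}\le R$, and put $w=\mathcal D_{B_2}(|g|^{1/n})$. Then $[w^p]_{B_1}\le C(d,n,p,\kappa,R)$.*

*Proof.* We prove the following assertion, for all $g$ and $R$, by induction on $k=0,\dots,n$.

$(\mathrm A_k)$ *If $k<n$, assume that $|\nabla^kg(0)|\ge1$ and put $B=B_{1/(2R)}$. If $k=n$, put $B=B_1$. Then $[w^p]_B\le C(d,n,p,\kappa,R)$.*

*Induction basis.* If $k=0$, then $|g|\ge\frac12$ on $B$. Since
$$\big||g(x)|^{1/n}-|g(y)|^{1/n}\big|\le|g(x)|^{1/n-1}|g(x)-g(y)|,$$
we have $w\le2R$ on $B$.

*Inductive step.* Let $1\le k\le n$, and put
$$\varrho(x):=R^{-1}\max_{0\le i<k}|\nabla^ig(x)|^{1/(k-i)}\in[0,1],\qquad\theta:=p\Big(1-\frac kn\Big)\in[0,1).$$
Taylor's formula and the binomial theorem give
$$|\nabla^ig(y)|\le\big(R\varrho(x)+R|x-y|\big)^{k-i},\qquad x,y\in B_2,\quad 0\le i<k. \tag{3.1}$$
In particular $\varrho$ is $1$-Lipschitz.

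Fix $x\in B$ with $\varrho(x)>0$. Put $\ell=\varrho(x)/2$ and $\hat g(y)=\ell^{-k}g(x+\ell y)$ for $y\in B_2$. Then $\|\hat g\|_{n,B_2}\le R':=(4R)^n$. For derivatives of order less than $k$ this follows from (3.1), and for the others from $\ell\le1$. By the definition of $\varrho$, we have $|\nabla^i\hat g(0)|\ge1$ for some $i<k$.

Put $c=1/(4R')$ and $U_x=B(x,c\varrho(x))$. Applying $(\mathrm A_i)$ to $\hat g$ and scaling back, we obtain
$$\big[\big(\mathcal D_{B(x,2\ell)}|g|^{1/n}\big)^p\big]_{U_x}\le C\ell^{-\theta}.$$
If $x'\in U_x$ and $y\in B_2\setminus B(x,2\ell)$, then $|x'-y|\ge\ell\ge\varrho(x')/4$. By (3.1), both $|g(x')|$ and $|g(y)|$ are at most $(5R|x'-y|)^k$. So the difference quotient of $|g|^{1/n}$ at these two points is at most $C\ell^{k/n-1}$. Altogether,
$$[w^p]_{U_x}\le C\varrho(x)^{-\theta}\le C/\varrho(x). \tag{3.2}$$

If $k=n$, then $\theta=0$, and (3.1) shows that $w\le R$ on $\{\varrho=0\}$. Lemma 2 with a constant function $F$ proves $(\mathrm A_n)$.

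If $k<n$, we apply Lemma 2 with $F=C\varrho^{-\theta}$. This is allowed by (3.2), since $\varrho\le2\varrho(x)$ on $U_x$ and $F=\infty$ on $\{\varrho=0\}$. It remains to bound $[\varrho^{-\theta}]_B$. Choose unit vectors $v_1,\dots,v_k$ and $\omega\in\mathbb C$, $|\omega|=1$, such that $\omega\,\partial_{v_1}\cdots\partial_{v_k}g(0)\ge1$. The function
$$G=\operatorname{Re}(\omega\,\partial_{v_1}\cdots\partial_{v_{k-1}}g)$$
satisfies $\|G\|_{2,B}\le R$, because $k+1\le n$. Hence $|\nabla G|\ge\frac12$ on $B$. Since $|G|\le R\varrho$, Lemma 3 gives the required bound. ∎

## 4. Proof of Theorem 3

### 4.1. Splitting

We recall the following from [18, Sections 4.2 and 4.3]. If $Q_{a^0}$ is a product of two coprime monic polynomials, then, by the inverse function theorem, this factorization extends to
$$Q_a=Q_{b(a)}Q_{b^*(a)} \tag{4.1}$$
for $a$ near $a^0$, with $b$ and $b^*$ analytic.

If $a_1^0=0$ and $\max_j|a_j^0|^{1/j}=1$, then $Q_{a^0}$ has at least two distinct roots. The set of such $a^0$ is compact. Hence for each of them (4.1) holds, with factors of positive degree, on a ball about $a^0$ whose radius depends only on $n$. On this ball the derivatives of $b$ and $b^*$ of order at most $n$ are bounded by $C(n)$.

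### 4.2. Induction on the degree

Replacing $a_j$ by $M^{-j}a_j$ divides the roots by $M$. So it suffices to show that
$$[(\mathcal D_{B_2}\Lambda)^p]_{B_1}\le C\qquad\text{if }\|a_j\|_{n,B_2}\le1\text{ for all }j.$$
For $n=1$ this is clear. Let $n\ge2$. The Tschirnhausen substitution $Z\mapsto Z-a_1/n$ changes $\mathcal D_{B_2}\Lambda$ by at most $1$ and keeps the norms of the coefficients bounded. After normalizing again, we may assume in addition that $a_1=0$. Put
$$\sigma:=\max_{2\le j\le n}|a_j|^{1/j}\le1,\qquad w:=1+\max_{2\le j\le n}\mathcal D_{B_2}(|a_j|^{1/j}).$$
Since $p<j/(j-1)$ for $2\le j\le n$, Proposition 1 gives $[w^p]_{B_1}\le C$. We have $\mathcal D_{B_2}\sigma\le w$, and every root has modulus at most $2\sigma$. Therefore
$$\mathbf d(\Lambda(x),\Lambda(y))\le4\sigma(x)+2w(x)|x-y|,\qquad x\ne y\in B_2. \tag{4.2}$$

*Step 1: The scale.* For $x\in B_1$ let $\varrho(x)$ be the largest $\ell\in(0,1]$ such that
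$$\ell\le\inf_{B(x,\ell)}\sigma,\qquad\sup_{B(x,\ell)}\sigma\le2\inf_{B(x,\ell)}\sigma,$$
and let $\varrho(x)=0$ if there is none. Both conditions pass to smaller balls contained in $B(x,\ell)$, so $\varrho$ is $1$-Lipschitz.

The conditions hold if $0<\ell\le\sigma(x)/3$ and $|\sigma-\sigma(x)|\le\sigma(x)/3$ on $B(x,\ell)$. For $|x-y|\le1$, the difference $|\sigma(x)-\sigma(y)|$ is bounded both by $w(x)|x-y|$ and by $|x-y|^{1/n}$. Hence
$$\varrho(x)\ge\frac{\sigma(x)}{3w(x)},\qquad\varrho(x)\ge\Big(\frac{\sigma(x)}3\Big)^n. \tag{4.3}$$
In particular $\varrho$ and $\sigma$ have the same zeros in $B_1$.

*Step 2: The local estimate.* Fix $x\in B_1$ with $\varrho(x)>0$, and put
$$\hat a_j(y)=\sigma(x)^{-j}a_j(x+\varrho(x)y),\qquad y\in B_1.$$
Then $|\hat a_j|\le2^j$ and $|\nabla^n\hat a_j|\le\varrho(x)^n\sigma(x)^{-j}\le1$. By (2.1), $\|\hat a_j\|_{n,B_1}\le C$. Moreover $\max_j|\hat a_j(0)|^{1/j}=1$.

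By Section 4.1 there is $c=c(d,n)\le\frac14$ such that $Q_{\hat a}$ splits on $B_{2c}$ into two factors of lower degree, whose coefficients have bounded norm $\|\cdot\|_{n,B_{2c}}$. Let $U_x=B(x,c\varrho(x))$. The induction hypothesis, applied to both factors, gives
$$[(\mathcal D_{2U_x}\Lambda)^p]_{U_x}\le C\big(\sigma(x)/\varrho(x)\big)^p.$$
Using (4.2) for the points outside $2U_x$, we find
$$\mathcal D_{B_2}\Lambda\le\mathcal D_{2U_x}\Lambda+C\sigma(x)/\varrho(x)+2w\qquad\text{on }U_x.$$
Let $f$ equal $(\mathcal D_{B_2}\Lambda)^p$ where $\mathcal D_{B_2}\Lambda>4w$, and $0$ elsewhere. The last two estimates imply
$$[f]_{U_x}\le C\big(\sigma(x)/\varrho(x)\big)^p. \tag{4.4}$$

*Step 3: Gluing.* By (4.2), $f=0$ on $\{\varrho=0\}$. For $x'\in U_x\cap B_1$ we have $\sigma(x)\le2\sigma(x')$ and $\varrho(x')\le2\varrho(x)$. So (4.3) gives $\sigma(x)/\varrho(x)\le12w(x')$. It also gives
$$\varrho(x)\big(\sigma(x)/\varrho(x)\big)^p\le3^p\varrho(x)^{1-p(1-1/n)}\le3^p.$$
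By (4.4), Lemma 2 applies with $F=Cw^p$ and $K=C$. Thus $[f]_{B_1}\le C$. Since $(\mathcal D_{B_2}\Lambda)^p\le f+(4w)^p$, Theorem 3 is proved. ∎

## 5. Pointwise estimates for the operator

### 5.1. Splitting and rescaling

Let $P$ satisfy (1)–(3) of Theorem 1 at $z_0=0$. Write $z=(t,x)$. We assume that the coefficient of $\partial_t^m$ does not vanish at $0$, and we divide by it. By (4.1), near $0$ we have
$$P(z,(Z,1))=\prod_{k=1}^h(Z-\mu_k(z))\cdot\prod_\nu E^\nu(z,Z).$$
The $\mu_k$ are real, distinct and Lipschitz. The $E^\nu$ are monic with $C^{r-1,1}$ coefficients, and $E^\nu(0,Z)=(Z-\lambda^\nu)^{r_\nu}$ with distinct $\lambda^\nu\notin\mathbb R$ and $r_\nu\le r$. Put $e=m-h$.

Fix a compact set $\mathcal K\subseteq\mathbb C\setminus\mathbb R$ whose interior contains the $\lambda^\nu$. Choose $c_0>0$ and $\kappa\ge1$ such that
$$c_0|\zeta|^2\le|\zeta_1-\lambda\zeta_2|^2\le c_0\kappa|\zeta|^2,\qquad\zeta\in\mathbb R^2,\ \lambda\in\mathcal K. \tag{5.1}$$
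From now on $\mathcal M$ refers to this $\kappa$.

Let $\varepsilon>0$ be small and put $\delta=\varepsilon^{4r}$. We replace every coefficient $a(z)$ by $a(\delta z)$ and keep the same notation. The following convention holds in Sections 5–7.

> *First $\varepsilon$ is taken sufficiently small, and then $\tau$ sufficiently large. Constants $C$ may depend on the original operator, on the constant in (1.2), and on the number $R$ of Section 6. They do not depend on $\varepsilon$, on $\tau$, or on the point under consideration.*

Let $\Lambda(z)$, $z\in B_4$, be the unordered tuple of the $e$ non-real roots $\lambda_j(z)\in\mathcal K$. The non-leading coefficients of $E^\nu(z,Z+\lambda^\nu)$ have norm $\|\cdot\|_{r,B_4}\le C\delta$, and $\delta^{1/r}=\varepsilon^4$. Apply Theorem 3 with $p=1$ to each of these polynomials, on balls of twice the size. Add the resulting potentials and $\varepsilon^4|z|^2$. This gives a function $\phi$ on $B_2$ with
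$$\phi(0)=0,\qquad\operatorname{Lip}(\phi)\le C\varepsilon^4,\qquad\mathcal M\phi\ge\mathcal D_{B_4}\Lambda+\varepsilon^4. \tag{5.2}$$

### 5.2. The scale

For $z\in B_1$ let $\rho=\rho(z)\in(0,1]$ be the unique solution of
$$\tau\rho\,\big(\operatorname{diam}\Lambda(B(z,\rho))+\varepsilon^4\rho\big)=1,\qquad\text{and put}\qquad\gamma(z):=\frac1{\varepsilon\rho(z)}. \tag{5.3}$$
The left-hand side of the equation increases under inclusion of balls, so $\rho$ is $1$-Lipschitz. We have $\varepsilon^4\tau\rho^2\le1$. Since $\Lambda$ is uniformly continuous, (5.3) then shows that $1/(\tau\rho)\to0$ uniformly as $\tau\to\infty$. Thus, for large $\tau$,
$$1\le\varepsilon\tau^{1/2}\le\gamma\le\tau. \tag{5.4}$$
For every $y\in B(z,\rho)$ we have $\operatorname{diam}\Lambda(B(z,\rho))\le4\rho\,\mathcal D_{B_4}\Lambda(y)$. So (5.2) and (5.3) give
$$\mathcal M(\tau\varepsilon^{-2}\phi)\ge\tfrac14\gamma(z)^2\qquad\text{in }B(z,\rho(z)). \tag{5.5}$$

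For fixed $z\in B_4$ consider the constant coefficient operators
$$L_{j,z}=\partial_t-\lambda_j(z)\partial_x,\qquad E_z=L_{1,z}\cdots L_{e,z}.$$
If $z\in B_1$ and $y\in B(z,\rho(z))$, then by (5.3) the roots at $y$ can be labelled so that
$$L_{j,y}=L_{j,z}+c_j\,\frac{\gamma(z)}\tau\,\partial_x,\qquad|c_j|\le\varepsilon. \tag{5.6}$$

### 5.3. The energy density

Let $H$ be the operator with symbol $\prod_k(\zeta_1-\mu_k\zeta_2)$, written with its coefficients on the left. If $h=0$, then $H=1$. We have $Pu(y)=(HE_yu)(y)$. Put
$$\mathcal H=\{H\}\cup\{\tau^{h-|\beta|}\partial^\beta:\ |\beta|<h\}.$$
For $z\in B_1$ let $\mathcal G_z$ be the set of constant coefficient operators $G_1\cdots G_e$ with
$$G_j\in\Big\{L_{j,z},\ \gamma(z),\ \frac{\gamma(z)}\tau\partial_t,\ \frac{\gamma(z)}\tau\partial_x\Big\}.$$
This set does not depend on the labelling of the roots. Define
$$N_zu(y):=\max_{T\in\mathcal H,\ G\in\mathcal G_z}|TGu(y)|,\qquad Nu(y):=N_yu(y).$$
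These are continuous functions of $y$ and of the $m$-jet of $u$ at $y$. The next two lemmas are inequalities between such functions, so for $u\in W^{m,2}$ they hold almost everywhere.

**Lemma 4.** *Let $z\in B_1$, and let $\chi$ be smooth with $|\nabla^k\chi|\le C\rho(z)^{-k}$ for $k\le m$. On $B_1\cap B(z,\rho(z)/4)$ we have*
$$C^{-1}N_zu\le Nu\le CN_zu, \tag{5.7}$$
$$|HE_z(\chi u)-\chi Pu|\le C\varepsilon\,Nu. \tag{5.8}$$

*Proof.* Fix a point $y$ of this set. The numbers $\gamma(y)$ and $\gamma(z)$ are comparable. By (5.6), every element of $\mathcal G_y$ is a linear combination of elements of $\mathcal G_z$ with bounded coefficients, and conversely. This is (5.7).

Again by (5.6), $E_y-E_z$ is a combination of elements of $\mathcal G_z$ with coefficients $O(\varepsilon)$. Hence $|Pu-HE_zu|\le C\varepsilon N_zu$ at $y$.

Let the superscript $(\alpha)$ denote differentiation of the symbol with respect to $\zeta$. By Leibniz's formula,
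$$HE_z(\chi u)-\chi HE_zu=\sum_{\alpha+\beta\ne0}\frac{\partial^{\alpha+\beta}\chi}{\alpha!\,\beta!}\,H^{(\alpha)}E_z^{(\beta)}u.$$
The operators $\tau^{|\alpha|}H^{(\alpha)}$ and $\gamma(z)^{|\beta|}E_z^{(\beta)}$ are bounded combinations of elements of $\mathcal H$ and $\mathcal G_z$, respectively. Since $\rho^{-1}=\varepsilon\gamma\le\varepsilon\tau$, each term is at most $C\varepsilon N_zu$. This proves (5.8). ∎

**Lemma 5.** *Put $W_j=\gamma^j(\gamma/\tau)^{\max\{r-j,0\}}$. On $B_1$ we have*
$$W_j\,|\partial^\alpha u|\le C\,Nu,\qquad|\alpha|=m-j,\quad1\le j\le m. \tag{5.9}$$
*In particular,*
$$\varepsilon^r|\partial^\alpha u|\le C\,Nu,\qquad|\alpha|\le m-r/2. \tag{5.10}$$

*Proof.* We use a known algebraic fact. Suppose we are given $e$ nonzero linear forms in two variables, of which at most $l\le e$ are proportional to any given one. Then the products of $e-l$ of them span the forms of degree $e-l$. This is trivial if $e=l$. If $e>l$, then by induction the products which contain the first form span all its multiples, a subspace of codimension one. By hypothesis some product is not such a multiple.

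Now let $0\le j\le e$ and $l=\min\{e,\max\{r,j\}\}$. The fact applies to the $L_{i,0}$. For small $\varepsilon$ the roots at $z\in B_1$ are close to those at $0$. So every derivative of order $e-l$ is a combination, with bounded coefficients, of products of $e-l$ of the $L_{i,z}$. In each product we fill $j$ of the $l$ free places with $\gamma$, and the others with $(\gamma/\tau)\partial_t$ or $(\gamma/\tau)\partial_x$. Since $l-j\le\max\{r-j,0\}$, it follows that $W_j\partial^{\alpha'}$ is a bounded combination of elements of $\mathcal G_z$ whenever $|\alpha'|=e-j$. This proves (5.9) if $h=0$.

If $h\ge1$, write $\alpha=\beta+\alpha'$ with $|\beta|=\min\{|\alpha|,h-1\}$. Then $|\alpha'|=e-j'$, where $j'=j-(h-|\beta|)$ lies between $0$ and $e$. So $\tau^{j-j'}W_{j'}|\partial^\alpha u|\le CNu$. This implies (5.9), because $W_{i+1}\le\tau W_i$ for all $i$.

Finally, by (5.4), $W_j=\gamma^r\tau^{j-r}\ge\varepsilon^r$ for $r/2\le j\le r$, and $W_j\ge1$ for $j>r$. This gives (5.10). ∎

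## 6. The Carleman estimate

Fix $R\ge1$ and put $X_k=\partial_t-\mu_k\partial_x$. A function $\psi:B_2\to\mathbb R$ and a measurable set $S\subseteq B_2$ form an *admissible pair* if
$$\operatorname{Lip}(\psi)\le R,\qquad\mathcal M\psi\ge-R\,\mathbf 1_S,\qquad X_k\psi\le-\tfrac12\ \text{ a.e., }\ 1\le k\le h.$$
The last condition is void for elliptic $P$. Given such a pair, we set
$$\Phi:=\psi+\varepsilon^{-2}\phi,\qquad\|v\|:=\|e^{\tau\Phi}v\|_{L^2(B_2)}.$$
By (5.2), $|\Phi-\psi|+|\nabla(\Phi-\psi)|\le C\varepsilon^2$. So $\operatorname{Lip}(\Phi)\le R+1$ and $X_k\Phi\le-\frac14$.

**Proposition 2.** *There are $\varepsilon_0>0$ and $C$, depending only on the original operator and on $R$, with the following property. Let $\varepsilon\le\varepsilon_0$, let $\tau$ be sufficiently large, and let $(\psi,S)$ be admissible. Then*
$$\|Nu\|\le C\,\|Pu\|$$
*for all $u\in W^{m,2}$ which have compact support in $B_1$ and vanish almost everywhere on $S$.*

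### 6.1. Estimates for the factors

Fix $z\in B_1$ and write $\gamma=\gamma(z)$. Let $V^k$ be the space of $W^{k,2}$ functions which have compact support in $B(z,\rho(z))$ and vanish almost everywhere on $S$. The gradient of a Sobolev function vanishes almost everywhere on its zero set. Hence differentiation maps $V^k$ to $V^{k-1}$.

**Lemma 6.** *Let $L=\partial_t-\lambda\partial_x$ with $\lambda\in\mathcal K$. Then*
$$\gamma\|v\|+\frac\gamma\tau\|\nabla v\|\le C\|Lv\|,\qquad v\in V^1.$$

*Proof.* For smooth real $\varphi$, the operator $T=e^\varphi Le^{-\varphi}=L-L\varphi$ has formal adjoint $T^*=-\bar L-\bar L\varphi$, and $[T^*,T]=2L\bar L\varphi$. This gives the classical inequality
$$\int|Lv|^2e^{2\varphi}\ge2\int(L\bar L\varphi)\,|v|^2e^{2\varphi}$$
for compactly supported $v\in W^{1,2}$. By (5.1) and (5.5),
$$L\bar L(\tau\Phi)\ge c_0\big(\tfrac14\gamma^2-\tau R\,\mathbf 1_S\big)\qquad\text{in }B(z,\rho(z)).$$
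Take for $\varphi$ the mollifications of $\tau\Phi$ and pass to the limit. The term with $\mathbf 1_S$ disappears, since $v=0$ on $S$. We obtain $\gamma\|v\|\le C\|Lv\|$.

Plancherel's theorem and (5.1), applied to $e^{\tau\Phi}v$, give $\|\nabla v\|\le C(\|Lv\|+\tau\|v\|)$. Since $\gamma\le\tau$, the lemma follows. ∎

**Lemma 7.** *If $v\in W^{h,2}$ has compact support in $B_2$, then $\|Tv\|\le C\|Hv\|$ for all $T\in\mathcal H$.*

*Proof.* We may assume that $h\ge1$. For compactly supported $g\in W^{1,2}$,
$$2\operatorname{Re}\int X_kg\;\bar g\,e^{2\tau\Phi}=-\int(2\tau X_k\Phi+\operatorname{div}X_k)\,|g|^2e^{2\tau\Phi}\ge\Big(\frac\tau2-C\Big)\|g\|^2.$$
Hence
$$\tau\|g\|\le C\|X_kg\|\le C\|\nabla g\|. \tag{6.1}$$
Let $H_k$ have the symbol $\prod_{i\ne k}(\zeta_1-\mu_i\zeta_2)$. Then $|X_kH_kv-Hv|\le C|\nabla^{h-1}v|$. By Lagrange interpolation, $|\nabla^{h-1}v|\le C\sum_k|H_kv|$. So (6.1) with $g=H_kv$ yields
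$$\tau\|\nabla^{h-1}v\|\le C\|Hv\|+C\|\nabla^{h-1}v\|.$$
The last term is absorbed for large $\tau$. The lower derivatives are then estimated by (6.1). ∎

**Lemma 8.** *We have $\|N_zv\|\le C\|HE_zv\|$ for all $v\in V^m$.*

*Proof.* Let $g\in V^{h+1}$ and $L=L_{j,z}$. We claim that
$$\gamma\|Hg\|+\frac\gamma\tau\|H\nabla g\|\le C\|HLg\|. \tag{6.2}$$
For $h=0$ this is Lemma 6. For $h\ge1$ apply Lemma 6 to $Hg\in V^1$. Commuting $H$ with $\nabla$ and with $L$ produces an error at most $C\|\nabla^hg\|$. By Lemma 7 this is at most $C\tau^{-1}\|H\nabla g\|$. It is absorbed, because $\gamma\ge\varepsilon\tau^{1/2}$ is large. This proves (6.2).

The factors of $G=G_1\cdots G_e\in\mathcal G_z$ commute, and any $e-1$ of them map $V^m$ into $V^{h+1}$. By (6.2) we may replace them one at a time by the $L_{j,z}$. So $\|HGv\|\le C\|HE_zv\|$. By Lemma 7, $\|TGv\|\le C\|HGv\|$ for $T\in\mathcal H$. ∎

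### 6.2. Proof of Proposition 2

Apply Lemma 1 to the function $\rho/4$ on $B_1$. We get balls $U_i$ with centers $z_i$. Take $\chi_i\in C_c^\infty(U_i)$ with $\chi_i=1$ on $\frac12U_i$ and $|\nabla^k\chi_i|\le C\rho(z_i)^{-k}$ for $k\le m$. By (5.7), Lemma 8, (5.8), and bounded overlap,
$$\|Nu\|^2\le C\sum_i\|N_{z_i}(\chi_iu)\|^2\le C\sum_i\|HE_{z_i}(\chi_iu)\|^2\le C\|Pu\|^2+C\varepsilon^2\|Nu\|^2.$$
Since $\|Nu\|$ is finite, the last term is absorbed for small $\varepsilon$. ∎

## 7. Proofs of Theorems 1 and 2

### 7.1. A maximum principle for the support

Let $u$ satisfy (1.2) near $0$. We replace it by $u(\delta z)$, as we did with the coefficients. If $u$ is vector valued, $Nu$ denotes the maximum over its components. Rescaling multiplies the term with $\partial^\alpha u$ in (1.2) by $\delta^{m-|\alpha|}\le\delta=\varepsilon^{4r}$. By (5.10), for all large $\tau$,
$$|Pu|\le C\varepsilon\,Nu\qquad\text{a.e. in }B_1. \tag{7.1}$$
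This is the only way in which (1.2) will be used. Let $\Gamma=\{\frac12\le|z|\le1\}$.

**Lemma 9.** *Let $\varepsilon$ be sufficiently small. Let $(\psi,S)$ be any admissible pair such that $u=0$ almost everywhere on $S$. If $0\in\operatorname{supp}u$, then*
$$\psi(0)\le\sup_{\Gamma\cap\operatorname{supp}u}\psi+C\varepsilon^2.$$

*Proof.* Take $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$, and apply Proposition 2 to the components of $\chi u$. By (7.1), the part of $\|P(\chi u)\|$ over $B_{1/2}$ is absorbed by $\|N(\chi u)\|$. Let $M$ be any real upper bound for $\Phi$ on $\Gamma\cap\operatorname{supp}u$. Using (5.10), we get
$$\varepsilon^r\|e^{\tau\Phi}u\|_{L^2(B_{1/2})}\le Ce^{\tau M}\|P(\chi u)\|_{L^2(\Gamma)}.$$
Letting $\tau\to\infty$ shows that $u=0$ on $B_{1/2}\cap\{\Phi>M\}$. Hence $\Phi(0)\le M$. The lemma follows, since $|\Phi-\psi|\le C\varepsilon^2$. ∎

### 7.2. Proof of Theorem 1

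After a rigid motion, $z_0=0$, the curve $\Sigma$ is a graph $t=o(x)$, and $u$ vanishes below it. The coefficient of $\partial_t^m$ is nonzero at $0$, since $\Sigma$ is noncharacteristic. After rescaling, $\overline{B_1}\cap\operatorname{supp}u$ lies in $\{t\ge-o(1)\}$ as $\varepsilon\to0$.

Take $S=\emptyset$ and
$$\psi=-t+b(\kappa t^2-x^2).$$
Here $b>0$ is fixed, independently of $\varepsilon$, and so small that $b(\kappa+1)\le1$ and $X_k\psi\le-\frac12$ on $B_2$. For $I\le A\le\kappa I$ we have $\operatorname{tr}(A\nabla^2\psi)=2b(\kappa A_{11}-A_{22})\ge0$. So the pair is admissible, with $R$ independent of $\varepsilon$. On $\Gamma\cap\{t\ge0\}$,
$$\psi=-t+b(\kappa+1)t^2-b|z|^2\le-b/4.$$
If $0\in\operatorname{supp}u$, Lemma 9 gives $0\le-b/4+o(1)$ as $\varepsilon\to0$, a contradiction. ∎

### 7.3. Proof of Theorem 2

We use the following result of Brenier [2] and McCann [16]. Let $Y\subseteq\mathbb R^2$ be a bounded measurable set with $|Y|>0$. Then there is a convex function $\beta$ on $\mathbb R^2$ such that
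$$\operatorname{Lip}(\beta)\le(|Y|/\pi)^{1/2},\qquad\det\nabla^2_{\rm ac}\beta=1\quad\text{a.e. on }Y.$$
Here $\nabla^2_{\rm ac}\beta$ is the absolutely continuous part of the Hessian, and $\nabla\beta$ is the optimal transport map from $Y$ to the centered disc of the same area. The singular part of the Hessian is nonnegative, and $\operatorname{tr}(AD)\ge2(\det A\det D)^{1/2}$ for nonnegative symmetric matrices $A,D$. Hence $\mathcal M\beta\ge2\cdot\mathbf 1_Y$.

We may assume that $0$ is a density point of $\{u=0\}$. Suppose that $0\in\operatorname{supp}u$. After rescaling, put $S=B_2\cap\{u=0\}$ and $Y=B_2\setminus S$. Then $|Y|>0$, and $|Y|\to0$ as $\varepsilon\to0$. Normalize $\beta(0)=0$ and put
$$\psi=-|z|^2+2\kappa\beta.$$
Then $\mathcal M\psi\ge-4\kappa+4\kappa\mathbf 1_Y=-4\kappa\mathbf 1_S$. So $(\psi,S)$ is admissible with $R=4\kappa+5$ for small $\varepsilon$. Lemma 9 gives $0\le-\frac14+o(1)$, a contradiction. Thus $u$ vanishes on a nonempty open set.

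Suppose now that $u\not\equiv0$. Since $\Omega$ is connected, there is an open disc, relatively compact in $\Omega$, on which $u=0$ and whose boundary meets $\operatorname{supp}u$. This contradicts Theorem 1. ∎

## 8. Applications

In this section $\Omega\subseteq\mathbb R^2$ is connected, all coefficients are of class $C^\infty$, and $P$ is elliptic with characteristic roots of multiplicity at most $r$.

### 8.1. Global solvability and Runge approximation

Let $P^{(\alpha)}_{(\beta)}$ be the operator with symbol $\partial_\zeta^\alpha\partial_z^\beta P(z,\zeta)$. The transpose of $P$ is
$${}^tP=(-1)^m\sum_\alpha\frac1{\alpha!}P^{(\alpha)}_{(\alpha)}. \tag{8.1}$$
It contains terms of order $m-1$, which are not covered by (1.2) when $r\ge3$. They are nevertheless harmless.

**Proposition 3.** *Theorem 2 remains true for smooth $P$ if the term $C\sum_{|\alpha|=|\beta|\ge1}|P^{(\alpha)}_{(\beta)}u|$ is added to the right-hand side of (1.2).*

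*Proof.* The new term keeps its form under rigid motions, and it scales like $Pu$. So it suffices to bound it by $C\varepsilon Nu$ after rescaling, since then (7.1) holds.

Let $|\alpha|=k$ with $1\le k\le m$. Fix $y\in B_1$ and the jet of $u$ at $y$. Write $\rho=\rho(y)$ and $\gamma=\gamma(y)$. For $z\in B(y,\rho)$ let $q(z)$ be the result of applying $P^{(\alpha)}$, with coefficients frozen at $z$, to $u$ at $y$.

By (5.6), with the roles of $y$ and $z$ exchanged, $|q|\le C\gamma^{-k}Nu(y)$. The $m$th derivatives of the rescaled coefficients are $O(\delta^m)$. So (5.9) gives
$$\rho^m|\nabla^mq|\le C(\rho\delta\tau/\gamma)^m\gamma^{-k}Nu(y)\le C\gamma^{-k}Nu(y),$$
because $\rho\delta\tau/\gamma=\varepsilon\delta\tau\rho^2\le\delta\varepsilon^{-3}\le1$. Both estimates hold whether or not $P$ has been divided by its leading coefficient. By (2.1), for $|\beta|=k$,
$$|P^{(\alpha)}_{(\beta)}u(y)|=|\partial^\beta q(y)|\le C(\rho\gamma)^{-k}Nu(y)=C\varepsilon^kNu(y).\qquad∎$$

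**Theorem 4.** *Let $\mathcal L$ be the sum of $P$ and an operator of order at most $m-r/2$. Then $\mathcal L:C^\infty(\Omega)\to C^\infty(\Omega)$ is surjective. If $\Omega'\subseteq\Omega$ is open and $\Omega\setminus\Omega'$ has no compact component, then every solution of $\mathcal Lu=0$ in $\Omega'$ is a limit in $C^\infty(\Omega')$ of solutions in $\Omega$.*

*Proof.* By Malgrange's theorem [15, Chapter III], both conclusions hold for any smooth elliptic operator whose transpose has the unique continuation property on connected open subsets of $\Omega$. By (8.1) and Proposition 3, ${}^t\mathcal L$ has this property. ∎

### 8.2. Symmetric operators

In the next result there is no condition on the roots, and none on the order of the lower terms.

**Theorem 5.** *Let $\mathcal L$ be a formally self-adjoint elliptic operator of order at most eight on $\Omega$ with smooth real coefficients. A solution of $\mathcal Lu=0$ which vanishes on a set of positive measure vanishes identically.*

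*Proof.* The roots come in conjugate pairs. So the order $m$ is even, and we may take $r=m/2\le4$. Let $P$ be the principal part. The operator $\mathcal L-\frac12(P+{}^tP)$ equals its own transpose and has order at most $m-1$. Since $m-1$ is odd, its order is in fact at most $m-2\le m-r/2$. Now use (8.1) and Proposition 3. ∎

### 8.3. Fully nonlinear equations

**Theorem 6.** *Let $J=\{\alpha:|\alpha|=m\text{ or }|\alpha|\le3m/4\}$ and let $F\in C^\infty(\Omega\times\mathbb R^J,\mathbb R)$. Let $u_1,u_2$ be smooth real solutions of*
$$F\big(z,(\partial^\alpha u)_{\alpha\in J}\big)=0,$$
*and assume that the linearization at $u_1$ is elliptic of order $m$. If $u_1=u_2$ on a set of positive measure, then $u_1\equiv u_2$.*

*Proof.* Let $X$ be the closed set on which the $m$-jets of $u_1$ and $u_2$ agree. Integrating the derivative of $F$ along the segment between the two jets gives a linear equation for $u_1-u_2$ with smooth real coefficients. It is elliptic on a disc around each point of $X$. There Theorem 2 applies with $r=m/2$.

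The set $X$ contains almost every point of $\{u_1=u_2\}$, and hence a density point. So the interior of $\{u_1=u_2\}$ is nonempty. Its boundary points in $\Omega$ would lie in $X$, so by Theorem 2 it is also closed in $\Omega$. ∎

## Appendix A. Optimality

The following example is obtained by the method of Cohen [5] and Pliś [20]; see also [13, Section 8.9]. We give the proof in order to have the precise Hölder class. Put $L=\partial_t+i\partial_x$ and $D=-i\partial_x$.

**Proposition 4.** *Let $r\ge2$ and $r/2<q\le r$ be integers, and put $\nu=2q-r$. Near $0$ there are functions $u\in C^\infty$ and $a\in\bigcap_{\beta<1}C^{\nu-1,\beta}$, both vanishing for $t\le0$, such that $0\in\operatorname{supp}u$ and*
$$L^ru=a\,D^qu.$$

For $q=r$ the operator $L^r-aD^r$ is elliptic near $0$ and has no lower order terms. This proves the first optimality statement in Section 1.1. The choice $q=\lfloor r/2\rfloor+1$ proves the second.

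*Proof.* For large $k$ put
$$\ell_k=\frac1{k\log^2k},\quad t_k=\sum_{j\ge k}\ell_j,\quad b_k=k\log^4k,\quad b_k'=b_k\Big(\frac{k-1}k\Big)^{2q/r},$$
and let $I_k=[t_k-\ell_k/3,\,t_k+\ell_k/3]$. Choose smooth functions $g_k(t)$ such that
$$g_k'=e^{2\pi i/r}b_k\ \text{ for }t\ge t_k-\ell_k/3,\qquad g_k'=b_{k+1}'\ \text{ for }t\le t_{k+1}+\ell_k/3,$$
and $|g_k^{(j+1)}|\le C_jb_k\ell_k^{-j}$ for $j\ge0$. Put
$$u_k=\exp\big(k^2(t+ix)+g_k(t)\big).$$
We fix the additive constants in the $g_k$ so that $|u_k|=|u_{k-1}|$ at $t=t_k$.

For $t\in I_k$, both $u_k$ and $u_{k-1}$ solve $L^rv=A_kD^qv$, where $A_k=b_k^rk^{-2q}$. There we also have
$$\partial_t\log|u_{k-1}/u_k|=b_k'-b_k\cos(2\pi/r)-2k+1\ge cb_k. \tag{A.1}$$

Let $\chi_k(t)\in[0,1]$ equal $1$ on $[t_{k+1}-\ell_{k+1}/6,\,t_k+\ell_k/6]$, have support in $(t_{k+1}-\ell_{k+1}/3,\,t_k+\ell_k/3)$, and satisfy $|\chi_k^{(j)}|\le C_j\ell_k^{-j}$. Put $u=\sum_k\chi_ku_k$. Since $\partial_t\log|u_k|\ge k^2/2$, the modulus of $u_k$ at $t_k$ decays faster than every power of $k$. By (A.1) it bounds all terms of the sum on the strip $t_{k+1}\le t\le t_k$. Each derivative costs only a power of $k$. So $u$ is smooth across $t=0$.

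Define $a=0$ for $t\le0$, $a=A_k$ for $|t-t_k|\le\ell_k/6$, and $a=L^ru/D^qu$ elsewhere. Consider the part of the $k$th strip where the last formula is used. There the sum consists of $u_k$ and at most one other term. By (A.1), that term is smaller by a factor
$$\exp(-c\,b_k\ell_k)=\exp(-c\log^2k).$$
Hence $D^qu\ne0$ on the closure of this part. So $0\in\operatorname{supp}u$, the function $a$ is smooth for $t>0$, and the equation holds. On the same part, $a$ differs from $k^{-2q}e^{-g_k}\partial_t^re^{g_k}$ by a function which, with all its derivatives, decays faster than every power of $k$. Since $\ell_k^{-1}\le b_k$, we obtain on the whole strip
$$|\nabla^ja|\le C_j\,k^{-2q}\,b_k^r\,\ell_k^{-j}=C_j\,k^{j-\nu}(\log k)^{4r+2j}.$$

Thus $a\in C^{\nu-1}$. For every $\beta<1$ we have $|\nabla^{\nu-1}a|\le C\ell_k^\beta$ and $|\nabla^\nu a|\le C\ell_k^{\beta-1}$ on the $k$th strip. Take two points, of which the one with larger $t$ lies in the $k$th strip. Use the second bound if their distance is at most $\ell_{k+1}$, and the first bound otherwise. This shows that $\nabla^{\nu-1}a$ is $\beta$-Hölder continuous. ∎
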